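\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{observation}[lemma]{Observation}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\SPD}{\textsf{SPD}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\ex}{\operatorname{ex}}

\title{The $\ell_1$ Distortion of Pathwidth and of\\ Shortest Path Decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Abraham, Filtser, Gupta and Neiman embedded every weighted graph with a shortest path decomposition (\SPD) of depth $k$, and hence every graph of pathwidth $k$, into $\ell_1$ with distortion $O(\sqrt k)$. They asked whether either bound can be improved. We answer both questions.

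For pathwidth $k$ we obtain distortion $k^{1/4+o(1)}$, and we show that $\Omega(k^{1/4})$ is necessary. For \SPD{} depth $k$ we prove a lower bound of $\Omega(\sqrt k)$, so the optimal distortion is $\Theta(\sqrt k)$. We also show that the multicommodity flow-cut gap of graphs of treewidth $k$ can be $\Omega(\sqrt k)$.
\end{abstract}

\section{Introduction}

A map $\phi$ from a metric space $(V,d)$ to a normed space has \emph{distortion} at most $D$ if, after scaling, $d(u,v)\le\|\phi(u)-\phi(v)\|\le D\,d(u,v)$ for all $u,v$. For graph metrics the target $\ell_1$ has a special role. The worst $\ell_1$ distortion over all edge weights on a graph equals the worst gap between sparsest cut and multicommodity flow on that graph \cite{LLR95,GNRS04}.

Gupta et al.\ \cite{GNRS04} conjectured that this gap is bounded on every proper minor-closed family. Lee and Sidiropoulos \cite{LS13} proved this for pathwidth $k$, with the bound $(4k)^{k^3+1}$. Abraham et al.\ \cite{AFGN22} reduced the bound to $O(\sqrt k)$. More generally, they embedded graphs of \SPD{} depth $k$ into $\ell_p$ with distortion $O(k^{\min\{1/p,1/2\}})$. This is optimal for each fixed $p>1$, even for pathwidth, and they left the case $p=1$ open. Recently OpenAI proved the conjecture for planar graphs \cite{OAI26a} and for treewidth $k$ \cite{OAI26b}. The latter proof gives no estimate of the dependence on $k$, so $O(\sqrt k)$ has remained the best bound for pathwidth. The best lower bound we know of is the $\Omega(\log k)$ given by $k$-vertex expanders \cite{LLR95}.

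\subsection{Our Results}

Our main result halves the exponent for pathwidth.

\begin{theorem}[Pathwidth Theorem]\label{thm:upper}
For every $\eta>0$, every weighted graph of pathwidth $k\ge1$ embeds into $\ell_1$ with distortion $O_\eta(k^{1/4+\eta})$.
\end{theorem}

The exponent $1/4$ is optimal, and no such improvement is possible for \SPD{} depth.

\begin{theorem}[Lower Bounds]\label{thm:lower}
For every $k$ there are weighted graphs
\begin{enumerate}
\item[(a)] of \SPD{} depth at most $k$ that require distortion $\Omega(\sqrt k)$ in $\ell_1$;
\item[(b)] of pathwidth at most $k$ that require distortion $\Omega(k^{1/4})$ in $\ell_1$;
\item[(c)] of treewidth at most $k$ that require distortion $\Omega(\sqrt k)$ in $\ell_1$.
\end{enumerate}
\end{theorem}

Thus the flow-cut gap for pathwidth $k$ is $k^{1/4+o(1)}$, and the \SPD{} theorem of \cite{AFGN22} is tight for every fixed $p\ge1$. By (c), the constant in \cite{OAI26b} grows at least polynomially. Table~\ref{tab} compares the bounds.

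\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline
\textbf{Graph family}&\textbf{This paper}&\textbf{Earlier upper bound}\\\hline\hline
Pathwidth $k$&$k^{1/4+o(1)}$ and $\Omega(k^{1/4})$&$O(\sqrt k)$ \cite{AFGN22}\\\hline
\SPD{} depth $k$&$\Omega(\sqrt k)$&$O(\sqrt k)$ \cite{AFGN22}\\\hline
Treewidth $k$&$\Omega(\sqrt k)$&a function of $k$ \cite{OAI26b}\\\hline
\end{tabular}
\caption{\small Distortion into $\ell_1$.}\label{tab}
\end{table}

\subsection{Technical Ideas}

A sum of $W$ Lipschitz functions with random signs has typical slope $\sqrt W$. This is the cost of treating $W$ distance scales at once, and in $\ell_2$ it cannot be avoided. In $\ell_1$ only the \emph{expected} slope matters. Suppose that we have built $f$ and wish to add $\pm\psi$. If $d\psi=\lambda\,df$ with $|\lambda|\le1/2$, then the slope is multiplied by $1\pm\lambda$ and its expectation does not change. We say that $f$ \emph{masks} $\psi$.

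Masking fails in the plane, where two gradients can be independent. We show that a graph of pathwidth $k$ can imitate the plane for only $k^{1/2+o(1)}$ consecutive scales. Suppose that a bag has $t$ vertices at the current scale. Long paths must funnel through these vertices, and near them two transversal families of paths cannot overlap evenly. So the two families lose a $t^{-1-o(1)}$ fraction of their overlap at this scale. The values of $t$ sum to about $k$ over all scales, and hence the overlap is gone after about $\sqrt k$ scales. At that resolution the graph has a single direction at each point, and masking is possible after a small correction. We therefore process the scales in blocks of about $\sqrt k$. Each block costs about $k^{1/4}$, and the costs of different blocks do not add up.

For the lower bounds we double squares of a grid at $m$ scales. A cut that distinguishes the two copies of a square must cross many lines more than once, and this gives distortion $\Omega(\sqrt m)$. The boundary of a square consists of a few shortest paths, so the \SPD{} depth is $O(m)$. Replacing each boundary by $O(m)$ portals gives treewidth $O(m)$ and pathwidth $O(m^2)$.

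\subsection{Other Related Work}

Redistributing slope at random along geodesics underlies the $\ell_1$ embeddings of series-parallel graphs \cite{GNRS04} and of the inverse limits of Cheeger and Kleiner \cite{CK13}. Symmetric perturbations $f\pm g$ also appear in \cite{OAI26b}, with a different mechanism. Our direction field is a quantitative analogue of the tangent fields of Alberti, Cs\"ornyei and Preiss \cite{ACP05}. Correcting a Lipschitz function against such a field follows the spirit of that work and of Bate \cite{Bat20}.

Our lower bound graph is a variant of the diamondfold of Lee and Sidiropoulos \cite{LS11}, who used it to prove a bound of $\Omega(\sqrt{\log n/\log\log n})$ for doubling metrics. Naor and Young \cite{NY18} later obtained the sharp bound for doubling metrics using the Heisenberg group. The idea of applying the diamondfold to \SPD{} depth comes from an early version of \cite{AFGN22}, whose proof was withdrawn. We give a self-contained argument that loses no logarithm. The use of monotone cuts is due to \cite{CK10,LR10}, and summing non-monotonicity over scales to \cite{CKN11}. Portals are from \cite{Aro98,Tal04}.

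\section{Preliminaries and Notation}

\emph{Decompositions.} A path decomposition is a sequence of vertex sets (\emph{bags}) such that every edge lies in a bag and the bags containing any one vertex are consecutive. In a tree decomposition the bags are indexed by a tree, and those containing a vertex form a subtree. Pathwidth and treewidth are the least possible maximum bag size, minus one.

An \SPD{} has the single \emph{cluster} $V$ at level~1. From each cluster $X$ we delete a shortest path $P_X$ of $G[X]$, and the components that remain are its children. The depth is the number of levels. A graph whose path decomposition has bags of size at most $k$ has an \SPD{} of depth at most $k$ \cite[Section~3]{AFGN22}. Write $d_X$ for the metric of $G[X]$ and $\rho_X(x)=d(x,V\setminus X)$, with $\rho_V=\infty$. If $x$ lies in a child $Y$ of $X$, then
\begin{equation}\label{eq:child}
\rho_Y(x)=\min\{\rho_X(x),\,d(x,P_X)\}.
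\end{equation}

\emph{Conventions for Theorem~\ref{thm:upper}.} Fix $\eta\le1/12$. We may assume that $k$ is a power of $2$ that is large in terms of $\eta$. The letters $C,c$ denote positive absolute constants that may change between occurrences. Logarithms are binary. Set
\[
\eps=1/\log k,\qquad Q=k^{10},\qquad \Lambda=2^{\lceil k^{1/2+3\eta}\rceil},\qquad \Gamma=\Lambda^{4\log k}.
\]
Subdividing edges raises pathwidth by at most $2$. After rounding the weights, scaling, subdividing and renaming $k$, we may assume that all edges have length $1$, that bags have size at most $k$, and that the \emph{original} vertices are at least $\Gamma^{20}$ apart. We fix an \SPD{} of depth at most $k$ of this graph.

We regard edges as unit intervals, and extend functions on $V$ linearly to them. A \emph{form} assigns a number to each point of an edge and each direction of travel, and changes sign with the direction. An example is the derivative $df$ of a Lipschitz function. Forms are bounded and measurable, and inequalities between them hold almost everywhere. A \emph{walk} runs from vertex to vertex along whole edges, and $\int_\gamma$ denotes integration by arc length along it.

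\subsection{Covers and Random Partitions}

\begin{lemma}[Cover Lemma]\label{lem:cover}
For each integer $r\ge1$ there is a set of \emph{hubs} $z\in V$, with $(1/r)$-Lipschitz functions $w_z:V\to[0,3]$ vanishing outside $B(z,3r)$. At each vertex at most $7k$ of these functions are nonzero, and one of them is at least $1$. Moreover, $V$ has a random partition into sets of diameter at most $6r$ that cuts each edge with probability $O(k/r)$.
\end{lemma}
\begin{proof}
Place hubs at spacing $r$ along each $P_X$. For such a hub let $w_z(x)=\frac1r\min\{\rho_X(x),(3r-d_X(x,z))_+\}$ on $X$, and let $w_z=0$ elsewhere. This changes by at most $1/r$ across any edge. Each cluster containing $x$ contributes at most $7$ nonzero values at $x$. Let $X$ be the deepest cluster with $\rho_X(x)>r$. By \eqref{eq:child} we have $d_X(x,P_X)\le r$, so some $w_z(x)\ge1$.

For the partition, round $\varphi=w/\|w\|_1$ as in \cite{KT02}. That is, repeatedly choose a uniform hub $z$ and a uniform $s\in[0,1]$, and assign to $z$ all unassigned $x$ with $\varphi_z(x)>s$. An edge $xy$ is cut with probability at most $\|\varphi(x)-\varphi(y)\|_1=O(k/r)$.
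\end{proof}

\section{The Embedding Algorithm}

We construct two random real functions $h$ and $f$, and map $v$ to the pair of random variables $(h(v),f(v))\in L_1\oplus L_1$. Finite subsets of $L_1$ embed isometrically into $\ell_1$.

\medskip\noindent\underline{\emph{First coordinate: pairs along a path.}} The function $h$ is given by the next lemma.

\begin{lemma}[Zigzag Lemma]\label{lem:zigzag}
There is a random $3$-Lipschitz function $h$ such that $\E|h(u)-h(v)|\ge d_X(u,v)/4$ whenever $u,v\in P_X$ and $d_X(u,v)\le\rho_X(u)/k^2$.
\end{lemma}

\noindent\underline{\emph{Second coordinate: masked bumps.}} Call a pair at distance $\Delta$ \emph{exposed} if one of its vertices $u$ has $\rho_X(u)\in[\Delta/100,\,2k^3\Delta]$ for some cluster $X$. Let $A_R$ be the set of vertices $x$ with $\rho_X(x)\in[R/\Gamma^2,R\Gamma]$ for some $X$. Put $L=\log^{3/2}k\cdot\sqrt{\log\Gamma}$.

\begin{lemma}[Bump Lemma]\label{lem:bump}
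Let $R\ge\Gamma^{10}$ be a power of $2$. There is a random $1$-Lipschitz $\Phi:V\to[-R,R]$, vanishing outside $A_R$, such that $\E|\Phi(u)-\Phi(v)|\ge c\Delta/L$ for each exposed pair at distance $\Delta\in(R/\Gamma,R]$.
\end{lemma}

\begin{lemma}[Masking Lemma]\label{lem:mask}
Let $r\ge\Gamma$ be a power of $2$. Let $K$ be a positive function such that $\log K$ is $1/(\Gamma r)$-Lipschitz, and suppose $|df|,|d\psi|\le K$. Then there are a $(\Gamma/r)$-Lipschitz function $\lambda$ with $|\lambda|\le1/2$ and functions $f_+,f_-$ such that
\[
|df_\pm|\le(1\pm\lambda+1/k)K,\qquad |f_\pm-(f\pm c_1\eps\psi)|\le CrK.
\]
Here $c_1>0$ is an absolute constant.
\end{lemma}

Start with $f=0$ and $K=1$, and choose a residue modulo $10$ uniformly. Run one \emph{round} for each $R=\Gamma^i$ with $i$ in this residue class and $\Gamma^{10}\le R\le\Gamma\operatorname{diam}(G)$, in decreasing order. Round $R$ is as follows.
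\begin{enumerate}
\item Draw a fresh $\Phi$ from Lemma~\ref{lem:bump}. Apply Lemma~\ref{lem:mask} with $\psi=K\Phi/2$ and $r=R/\Gamma^4$.
\item Fix $(C\Gamma^2/R)$-Lipschitz cutoffs $\chi,\chi'$ with values in $[0,1]$. We require $\chi=1$ within distance $1$ of $A_R$, $\chi'=1$ on the support of $\chi$, and $\chi'=0$ beyond distance $R/(2\Gamma^2)$ from $A_R$.
\item Choose a uniform sign and update
\[
f\leftarrow f+\chi\,(f_\pm-f),\qquad K\leftarrow K\,(1\pm\chi\lambda+2\chi'/k).
\]
\end{enumerate}

\section{The Analysis}

\begin{lemma}[Expansion Bound]\label{lem:exp}
The rounds are well defined. At all times $|df|\le K$ and $1\le\E K\le e^2$ pointwise. In particular $\E|f(u)-f(v)|\le e^2d(u,v)$.
\end{lemma}

\begin{lemma}[Contraction Bound]\label{lem:con}
Original vertices at distance $\Delta$ satisfy $\E|h(u)-h(v)|+\E|f(u)-f(v)|\ge c\eps\Delta/L$.
\end{lemma}

Since $L/\eps\le k^{1/4+2\eta}$ and $\eta$ is arbitrary, these two lemmas prove Theorem~\ref{thm:upper}.

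\subsection{Bounding the Expansion: Proof of Lemma~\ref{lem:exp}}

We show by induction that at the start of round $R$ we have $|df|\le K$, and that $\log K$ is $1/(\Gamma R)$-Lipschitz. Since $|\Phi|\le R$, this gives $|d\psi|\le K$, so Lemma~\ref{lem:mask} applies. The slope of the new $f$ is at most
\[
(1-\chi)K+\chi(1\pm\lambda+1/k)K+|d\chi|\,|f_\pm-f|.
\]
Where $d\chi\ne0$ we have $\psi=0$, so the last term is at most $(C\Gamma^2/R)\,rK\le K/k$. Hence the slope is at most the new $K$. The new $\log K$ has Lipschitz constant at most $C\Gamma^5/R$. This is less than the $\Gamma^9/R$ needed for the next round.

Conditioned on the past, a round multiplies the expectation of $K(y)$ by $1+2\chi'(y)/k$. If $\chi'(y)>0$, then a vertex $x$ nearest to $y$ has $\rho_X(x)\in[R/(3\Gamma^2),2R\Gamma]$ for some $X$. Each of the at most $k$ clusters containing $x$ accounts for at most one round. So $1\le\E K(y)\le(1+2/k)^k$. \qed

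\subsection{Bounding the Contraction: Proof of Lemma~\ref{lem:con}}

Suppose first that the pair is not exposed. Let $X$ be the deepest cluster with $\rho_X(u)>k^3\Delta$. By \eqref{eq:child}, both $u$ and $v$ are within $2k^3\Delta$ of $P_X$. Applying \eqref{eq:child} again, and using that the pair is not exposed, we find $u',v'\in P_X$ within $\Delta/100$ of $u,v$. Then $\Delta/2\le d_X(u',v')\le2\Delta\le\rho_X(u')/k^2$. Lemma~\ref{lem:zigzag} gives $\E|h(u)-h(v)|\ge\Delta/8-6\Delta/100$.

Now let the pair be exposed. With probability $1/10$ there is a round with $\Delta\in(R/\Gamma,R]$, and we condition on this. The bounds on $\E K$ hold for each residue. This round adds $\pm c_1\eps\psi+O(rK)$ to $f$. The later rounds change $f(u)$ and $f(v)$ by $O(R/\Gamma^{10})$ in total, in expectation. Since $\log K$ varies slowly,
\[
|\psi(u)-\psi(v)|\ge\tfrac12K(u)|\Phi(u)-\Phi(v)|-CK(u)\Delta/\Gamma.
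\]
The sign is uniform, $\Phi$ is independent of $K$, and $1\le\E K\le e^2$. Hence $\E|f(u)-f(v)|\ge c\eps\Delta/L-C\Delta/\Gamma$, and the second term is negligible. \qed

\section{Zigzags and Bumps: Proofs of Lemmas~\ref{lem:zigzag} and~\ref{lem:bump}}

\begin{proof}[Proof of Lemma~\ref{lem:zigzag}]
Start with $h$ equal to the distance from an endpoint of $P_V$, which handles $X=V$. Process the other levels in order, and suppose that $h$ is currently $\ell$-Lipschitz, with $\ell\ge1$.

For each cluster $X$ of the current level, identify $P_X$ with an interval of $\R$, and extend $h$ and $\rho_X$ by constants beyond its ends. In a randomly shifted dyadic grid, take the maximal intervals $S$ with $|S|\le\min_S\rho_X/k$. On each $S$ replace $h$, by a fair coin, with the largest or the smallest $\ell$-Lipschitz function that has the same values at the ends of $S$. The new function is $\ell$-Lipschitz along $P_X$, and it differs from the old one by at most $\ell\rho_X/k$.

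Keep the old values outside the clusters of this level. Consider two vertices that now have values. If they lie on one path $P_X$ and a shortest path between them stays in $X$, their values differ by at most $\ell$ times their distance. Otherwise a shortest path between them visits a vertex outside all these clusters, so the two changes total at most $\ell/k$ times their distance. The values are therefore $(1+1/k)\ell$-Lipschitz. Extend them to $V$ with the same constant. The final constant is at most $e$, and later levels do not change $h$ on $P_X$.

The interval $S$ containing $u$ has length at least $\rho_X(u)/(4k)$. So with probability at least $1/2$, the vertices $u,v$ lie in the same half of $S$. The two extreme functions have breakpoints symmetric about the midpoint of $S$. One of them therefore has constant slope $\pm\ell$ on that half.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bump}]
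For each power of two $r\in[R/\Gamma^2,2R]$, take $w$ from Lemma~\ref{lem:cover}. Let $F_r=w^q/\|w^q\|_2$, where $q=\log k$ and powers are coordinatewise. H\"older's inequality gives
\[
\|w^{q-1}\|_2\le(7k)^{1/(2q)}\|w^q\|_2^{1-1/q}\le C\|w^q\|_2,
\]
so $F_r$ is $(Cq/r)$-Lipschitz. Delete the coordinates $z$ with $B(z,3r)\not\subseteq A_R$, and put $F=\bigoplus_r rF_r$. This map is $(Cq\sqrt{\log\Gamma})$-Lipschitz, has norm $O(R)$, and vanishes outside $A_R$. Let $\Phi_0$ be its inner product with a vector of random signs.

Let $L'$ be a large constant multiple of $L$. Call $x\in A_R$ \emph{good} if $|\Phi_0(x)|\le L'\min\{R,d(x,V\setminus A_R)\}$ and $|\Phi_0(x)-\Phi_0(z)|\le L'd(x,z)$ for every hub $z$, of any of these scales, with $w_z(x)>0$. There are at most $k^2$ conditions. By Hoeffding's inequality, $x$ is good with probability at least $1-1/k$. Call all vertices outside $A_R$ good as well.

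Vertices at distance at most $r/2$ share a hub of scale $r$. So all good $x,y$ satisfy $|\Phi_0(x)-\Phi_0(y)|\le24L'(d(x,y)+R/\Gamma^2)$. Define
\[
\Phi_1(x)=\min_{y\text{ good}}\big(\Phi_0(y)+24L'd(x,y)\big),
\]
truncated to $[-L'R,L'R]$, with $\Phi_1=0$ if there is no good vertex. Then $\Phi_1$ vanishes outside $A_R$, and it is within $24L'R/\Gamma^2$ of $\Phi_0$ at good vertices. Set $\Phi=\Phi_1/(24L')$.

For an exposed pair with witness $u$, choose $r\in[\Delta/2400,\Delta/1200]$. Then $B(u,6r)\subseteq A_R$. So the nonzero coordinates of $F_r(u)$ are all retained, and they vanish at $v$. Thus $\|F(u)-F(v)\|_2\ge r$. By the Paley--Zygmund inequality, with constant probability $|\Phi_0(u)-\Phi_0(v)|\ge r/2$ and both vertices are good. The error $L'R/\Gamma^2$ is negligible compared with $r$.
\end{proof}

\section{The Masking Lemma: Proof of Lemma~\ref{lem:mask}}

The next lemma, proved in Section~\ref{sec:direction}, says that two forms are nearly proportional along all long walks. The exception is a region $\omega$, which is avoided by walks on which the first form is steep.

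\begin{lemma}[Direction Lemma]\label{lem:dir}
Let $r\ge\Lambda$ be a power of $2$. Let $\alpha_1,\alpha_2$ be forms bounded by $1$. Suppose that on every ball of radius $Qr$, each of them is pointwise within $\eps$ of the derivative of some function. Then there are $(\Lambda/r)$-Lipschitz functions $\lambda:G\to[-2,2]$ and $\omega:G\to[0,1]$ such that every walk $\gamma$ of length $r$ satisfies
\begin{equation}\label{eq:dir}
\int_\gamma(\alpha_2-\lambda\alpha_1-\omega)\le C\eps r,\qquad
\int_\gamma\big(\omega-3(1-\alpha_1)\big)\le C\eps r.
\end{equation}
\end{lemma}

We also need to pass from long walks to pointwise bounds.

\begin{observation}\label{obs:round}
Let $\log K$ be $(1/r)$-Lipschitz. Let $\sigma$ be a form and $u,b$ functions, with $0\le b\le CK$ and $|du-\sigma|\le CK$. If $\int_\gamma(du-\sigma)\le\int_\gamma b$ for all walks of length $r$, then some function $\tilde u$ satisfies $|d\tilde u-\sigma|\le b$ and $|\tilde u-u|=O(rK)$.
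\end{observation}
\begin{proof}
For a vertex $y$, let $\tilde u(y)$ be the infimum of $u(x)+\int_\gamma(\sigma+b)$ over all $x$ and all walks $\gamma$ from $x$ to $y$. Cut $\gamma$ into walks of length $r$ and a shorter final one. This shows that $u(y)-O(rK(y))\le\tilde u(y)\le u(y)$. Across each edge, the increment of $\tilde u$ is within $\int b$ of $\int\sigma$. So we can interpolate inside the edge as required.
\end{proof}

Put $n=\log k$ and $r_i=r/\Lambda^{3i}$. Starting from $(\psi_0,\lambda_0,\tau_0)=(\psi,0,1)$, we construct triples for $i\le n$ such that
\[
|d\psi_i-\lambda_i\,df|\le\tau_iK,\qquad \eps^i\le\tau_i\le(1+C_1\eps)^i=O(1),
\]
and such that $\lambda_i,\tau_i$ are $O(\Lambda^{-2}/r_i)$-Lipschitz.

On a ball of radius $Qr_i$, the functions $\log K$, $\lambda_i$ and $\tau_i$ vary by $O(Q/\Lambda^2)$, which is much less than $\eps^{n+1}$. So Lemma~\ref{lem:dir} applies at scale $r_i$ to
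\[
\alpha_1=df/K,\qquad \alpha_2=(d\psi_i-\lambda_i\,df)/(\tau_iK).
\]
Let $\lambda^*,\omega$ be the resulting functions, and set
\[
\lambda_{i+1}=\lambda_i+\tau_i\lambda^*,\qquad \tau_{i+1}=\tau_i\,(C_1\eps+\omega).
\]
These are $O(\Lambda/r_i)$-Lipschitz, as required. On a walk of length $r_i$, the weight $\tau_iK$ is constant up to a factor $1+\eps$. Multiply \eqref{eq:dir} by this weight. For a large enough absolute constant $C_1$ we get
\[
\int_\gamma(d\psi_i-\lambda_{i+1}df)\le\int_\gamma\tau_{i+1}K,\qquad
\int_\gamma\tau_{i+1}K\le C\eps\int_\gamma\tau_iK+C\int_\gamma(K-df).
\]
By the first inequality, Observation~\ref{obs:round} provides $\psi_{i+1}$ with $|\psi_{i+1}-\psi_i|=O(r_iK)$. The second inequality extends by concatenation to walks of length $r$. Iterating it, with $C\eps\le1/2$, gives
\begin{equation}\label{eq:tau}
\int_\gamma\tau_nK\le\frac1k\int_\gamma K+C\int_\gamma(K-df).
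\end{equation}

We have $|\lambda_n|=O(1/\eps)$. So for small $c_1$ the function $\lambda=c_1\eps\lambda_n$ is bounded by $1/2$, and it is $(\Gamma/r)$-Lipschitz. Pointwise,
\[
d(f\pm c_1\eps\psi_n)\le(1\pm\lambda)\,df+c_1\eps\tau_nK\le(1\pm\lambda)K-\tfrac12(K-df)+c_1\eps\tau_nK.
\]
By \eqref{eq:tau}, the integral of the right side over a walk of length $r$ is at most $\int_\gamma(1\pm\lambda+1/k)K$. Observation~\ref{obs:round} with $\sigma=0$ now gives $f_\pm$. \qed

\section{The Direction Lemma: Proof of Lemma~\ref{lem:dir}}\label{sec:direction}

We use a statement about forests drawn in the plane, proved in Section~\ref{sec:cross}. In a rooted forest every node counts as its own ancestor, and its \emph{depth} is its number of ancestors. A \emph{track} is a step function from $[0,1)$ to the nodes such that, of any two consecutive values, one is an ancestor of the other. Norms on $\R^2$ are maximum norms.

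\begin{lemma}[Crossing Lemma]\label{lem:cross}
There are $M$ and $C_\eta$, depending only on $\eta$, such that the following holds for $t\ge M$. Let $\pi$ map the nodes of a finite rooted forest to $\R^2$. Consider two finite weighted families of tracks, of total weight $w$, with some points of each track marked. Suppose that each marked point $s$ of a track $\gamma$ in family $i\in\{1,2\}$ satisfies
\begin{equation}\label{eq:marked}
\|\pi(\gamma(s'))-\pi(\gamma(s))-(s'-s)e_i\|\le(|s'-s|+t^{-6})/M\qquad\text{for all }s'.
\end{equation}
Let $\mu_i(p)$ be the weighted length of the marked points of family $i$ at node $p$, and let $m=w-2\sum_p\sqrt{\mu_1(p)\mu_2(p)}$. Then the tracks that visit a node of depth at most $t$ have total weight at most $w/4+C_\eta t^{1+3\eta}m$.
\end{lemma}

The admissible pairs $(\lambda,\omega)$, specified on $V$, form a compact convex set. The conditions \eqref{eq:dir} are finitely many affine inequalities. By the minimax theorem it suffices to satisfy them on average, for an arbitrary distribution over these inequalities. Fix such a distribution, and let $\gamma$ be the walk of the random inequality. A \emph{position} consists of $\gamma$ and a uniform $s\in[0,r)$, and $x=\gamma(\lfloor s\rfloor)$ is its vertex. We will construct a random pair $(\lambda,\omega)$ and then take its expectation. Set
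\[
t=\sqrt k,\quad W_0=\lceil k^{1/2+2\eta}\rceil,\quad \theta=c\eps^2/M,\quad W=W_0\lceil\theta^{-4}\rceil,\quad r_j=r/Q^j,
\]
with $c$ small, and note that $4Q^W\le\Lambda$. Cut each walk into \emph{$j$-pieces} of length $r_j$.

\paragraph{Cells.} Draw independent partitions from Lemma~\ref{lem:cover} at the scales $\sqrt Q\,r_j$, for $0\le j\le W$. The \emph{cells} of $\cP_j$ are the connected components of the parts of the common refinement of partitions $0,\dots,j$. The $\cP_j$ are nested. Cells of $\cP_j$ have diameter at most $6\sqrt Q\,r_j$ in $G$, and $\cP_j$ cuts an edge with probability $O(k/(\sqrt Q\,r_j))$.

\paragraph{Labels.} On a ball of radius $Qr$ around each cell of $\cP_0$, choose a map $\pi$ to $\R^2$ whose derivative is within $\eps$ of $(\alpha_1,\alpha_2)$. Let $\xi_j$ be the average of $d\pi$ over the $j$-piece of the position, with $\xi_j=0$ if $\cP_0$ cuts the walk. Given $\cP_0$, this is a bounded martingale.

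Choose $a$ uniformly among the multiples of $W_0$ in $[0,W)$, and put $b=a+W_0$. Orthogonality of martingale increments gives $\E\|\xi_b-\xi_a\|=O(\theta^2)$. The \emph{label} $\zeta$ of a position is $\xi_a$ rounded to $\theta\mathbb Z^2$. A position is \emph{straight} if $\|\xi_b-\xi_a\|$ has average at most $\theta$ on every interval of its $a$-piece that contains it. By the Hardy--Littlewood maximal inequality, this fails with probability $O(\theta)$. If $s$ is straight and its walk is uncut, then all $s'$ in its $a$-piece satisfy
\begin{equation}\label{eq:straight}
\|\pi(\gamma(s'))-\pi(\gamma(s))-(s'-s)\zeta\|\le2\theta|s'-s|+Cr_b.
\end{equation}

\paragraph{Forests.} For $a\le j<b$ and $D\in\cP_j$, the \emph{nodes} of $D$ are the cells of $\cP_{j+1}$ inside $D$.

\begin{claim}\label{cl:forest}
Given the cells and $a$, we can randomly drop nodes, each with probability $O(1/Q)$, and arrange the remaining nodes of each $D$ in a rooted forest, with two properties. Of two nodes joined by an edge of $G$, one is an ancestor of the other. Moreover $\sum_{a\le j<b}\E\operatorname{depth}_j(x)=O((W_0+k)\log k)$, where $\operatorname{depth}_j(x)$ is the depth of the node containing $x$, or $0$ if that node is dropped.
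\end{claim}
\begin{proof}
Fix a bag $B(y)\ni y$ for every vertex $y$. For a given $D$, lay the bags out on a line in order. Bag $B$ gets an interval of length $\Pr[x\in D,\,B(x)=B]$, plus an arbitrarily small positive amount. A node $p$ is connected, so the bags that meet it cover an interval $I_p$. Let $J_p$ be the smallest interval of a randomly shifted dyadic grid that contains $I_p$. Drop $p$ if $|J_p|>Q|I_p|$. Since $\Pr[|J_p|>2^i]\le|I_p|/2^i$, the dropping probability is $O(1/Q)$, and $\E[|J_p|;\,p\text{ kept}]=O(|I_p|\log k)$.

Order the kept nodes by inclusion of the $J_p$, with larger intervals higher and ties broken by a fixed order. This defines a forest. Adjacent nodes share a bag, so they are comparable. If $p$ is an ancestor of the node of $x$, then $J_p$ contains the interval of $B(x)$. Therefore
\[
\E[\operatorname{depth}_j(x);\,x\in D]\le C\log k\sum_p|I_p|.
\]
Up to the arbitrarily small additions, $\sum_p|I_p|=\E[t_j(x);\,x\in D]$, where $t_j(x)$ is the number of nodes of $x$'s cell in $\cP_j$ that meet $B(x)$. The nodes counted by $t_j(x)$ that do not contain $x$ are disjoint over all $j$, and each contains a vertex of $B(x)$. So $\sum_j(t_j(x)-1)\le k$.
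\end{proof}

\paragraph{Transversal labels separate.} A position \emph{survives to $j$} if its walk is not cut by $\cP_0$ and, for each $a\le i\le j$, its $i$-piece
\begin{itemize}
\item contains a straight position,
\item lies in one cell of $\cP_i$, and
\item if $i<b$, meets no dropped node of that cell.
\end{itemize}
This event depends on the position only through its $j$-piece. An $i$-piece is cut by $\cP_i$ with probability $O(k/\sqrt Q)$, and it meets $O(k\sqrt Q)$ nodes in expectation. So a position fails to survive to $b$ with probability $O(\theta+k^2/\sqrt Q)=O(\eps)$.

Fix all the randomness except the position. Let $\mu_j^\zeta(D)$ be the probability that the position survives to $j$, has label $\zeta$, and has $x\in D$. For labels with $|\det(\zeta,\zeta')|\ge\eps^2$, define
\[
H_j=\sum_{D\in\cP_j}\sqrt{\mu_j^\zeta(D)\,\mu_j^{\zeta'}(D)}.
\]
By Cauchy--Schwarz, $1\ge H_a\ge\dots\ge H_b$.

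Let $j<b$, and let $D\in\cP_j$ have $\mu=\mu_j^\zeta(D)>0$ and $\mu'=\mu_j^{\zeta'}(D)>0$. We apply Lemma~\ref{lem:cross} to the forest of $D$.
\begin{itemize}
\item The tracks are the surviving $j$-pieces in $D$ with labels $\zeta$ and $\zeta'$, rescaled to length $1$. Their weights are their probabilities multiplied by $\sqrt{\mu'/\mu}$ and $\sqrt{\mu/\mu'}$ respectively. Thus $w=2\sqrt{\mu\mu'}$.
\item The marked points are the positions that survive to $j+1$.
\item A node is placed at $T\pi(y)/r_j$, where $y$ is any of its vertices and $T$ is the linear map taking $\zeta,\zeta'$ to $e_1,e_2$.
\end{itemize}
We have $\|T\|=O(\eps^{-2})$, and every marked point is within $r_{j+1}$ of a straight position. So \eqref{eq:straight} bounds the left side of \eqref{eq:marked} by $C\eps^{-2}(\theta|s'-s|+Q^{-1/2})$. This implies \eqref{eq:marked}.

The values of $w$ and $m$, summed over $D$, are $2H_j$ and $2(H_j-H_{j+1})$. Let $p_D=\Pr[x\in D,\operatorname{depth}_j(x)>t]$. Tracks that visit only nodes of depth greater than $t$ have weight at most $\sqrt{\mu'p_D}+\sqrt{\mu p_D}$. Summing over $D$ and using Cauchy--Schwarz gives
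\[
\tfrac34H_j\le\sqrt{\Pr[\operatorname{depth}_j(x)>t]}+C_\eta t^{1+3\eta}(H_j-H_{j+1}).
\]
Average over $a\le j<b$, take expectations, and use Claim~\ref{cl:forest}:
\begin{equation}\label{eq:H}
\E H_b\le C\sqrt{\frac{(1+k/W_0)\log k}{t}}+\frac{2C_\eta t^{1+3\eta}}{W_0}=O_\eta(k^{-\eta/2}).
\end{equation}

\paragraph{The direction field.} For $D\in\cP_b$, let $\zeta_D=(z_1,z_2)$ maximize $\mu_b^\zeta(D)$ among the labels of norm at least $\eps$. On $D$ set
\[
(\lambda,\omega)=\begin{cases}(z_2/z_1,\,0)&\text{if }|z_2|\le2|z_1|,\\(0,\,1)&\text{otherwise.}\end{cases}
\]
A label $\zeta$ with $\|\zeta\|<\eps$ or $|\det(\zeta,\zeta_D)|<\eps^2$ is within $O(\eps)$ of the line $\R\zeta_D$. Every other label has $\mu_b^\zeta(D)\le(\mu_b^\zeta(D)\mu_b^{\zeta_D}(D))^{1/2}$. There are $O(\theta^{-4})$ pairs of labels, so by \eqref{eq:H} these other labels have expected total mass at most $\eps$.

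A surviving $b$-piece has $\|\xi_b-\zeta\|\le2\theta$. Hence, with probability $1-O(\eps)$, the $b$-piece of the position lies in one cell $D$, and the average $(y_1,y_2)$ of $(\alpha_1,\alpha_2)$ over it is within $O(\eps)$ of $\R\zeta_D$. On such a piece both integrands in \eqref{eq:dir} have average at most $O(\eps)$. Indeed, if $\omega=0$ then $|y_2-\lambda y_1|=O(\eps)$. If $\omega=1$ then $y_2\le1$ and $y_1\le1/2+O(\eps)\le2/3$. On the remaining pieces the integrands are bounded, so \eqref{eq:dir} holds on average.

Finally, $\lambda$ and $\omega$ agree at the two ends of an edge unless $\cP_W$ cuts it. This has probability at most $1/r_W$. So their expectations are $(4/r_W)$-Lipschitz, and $4/r_W\le\Lambda/r$. \qed

\section{The Crossing Lemma: Proof of Lemma~\ref{lem:cross}}\label{sec:cross}

All distances in this section are between images under $\pi$. Let $\beta=1-2\eta$. We choose a large integer $A$ depending on $\eta$, and then a large power $M$ of $A$. Put $\kappa=M^{\eta/8}$. The lengths $\delta$ and $R$ range over $1,A^{-1},A^{-2},\dots$. Cut each track into \emph{$R$-pieces} of length $R$, each carrying the weight of its track. The \emph{top} of a piece is the highest node that it visits. It is an ancestor of all the nodes of the piece.

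Let $n(p,\rho)$ be the number of ancestors of $p$ within distance $\rho$ of $p$. Call $p$ \emph{$(\delta,\nu)$-sparse} if $n(p,\rho)\le\nu\rho^\beta$ for all real $\rho\ge\delta$. We use the following facts.
\begin{enumerate}
\item[(F1)] If $p$ is $(\delta,\nu)$-sparse and $R\ge\delta$, then its ancestors within distance $20R$ are $(R,21\nu)$-sparse.
\item[(F2)] A ball of radius $\rho\ge\delta$ contains at most $2\nu\rho^\beta$ of the $(\delta,\nu)$-sparse ancestors of any node. (Consider the deepest of them.)
\item[(F3)] Let $R\ge t^{-6}$. All nodes of an $R$-piece of family $i$ are within $2R$ of any marked point of the piece, and within $2R/M$ of it in coordinate $3-i$.
\item[(F4)] On a track of family $i$, the marked points whose $i$th coordinate lies in an interval of length $\rho\ge t^{-6}$ lie in a parameter interval of length $2\rho$.
\item[(F5)] The unmarked weighted length is at most $m$, and $\sum_p(\mu_i(p)-2\mu_{3-i}(p))_+\le12m$.
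\end{enumerate}
Facts (F3) and (F4) follow from \eqref{eq:marked}. Fact (F5) holds because $m$ equals the unmarked length plus $\sum_p(\sqrt{\mu_1(p)}-\sqrt{\mu_2(p)})^2$.

Let $U(\delta,\nu)$ be the total weight of the $\delta$-pieces whose top is $(\delta,\nu)$-sparse. A track that visits a node of depth at most $t$ is counted in $U(1,t)$. So it suffices to bound $U(1,t)$.

Fix $\nu$ and $\delta\ge t^{-5}$. Call the $(\delta,21^2\nu)$-sparse nodes \emph{ports}. For an $R$-piece $P$ with $R\ge\delta$, let $c(P)$ be the number of ports among the ancestors of its top that lie within $10R$ of the top. By (F2), $c(P)\le C\nu R^\beta$. Let $N(R)$ be the weighted sum of $c(P)$ over the $R$-pieces that contain a marked point.

\begin{claim}\label{cl:one}
$U(\delta,\nu)\le C\big(m/\delta+U(\delta/M,21\kappa\nu)+N(\delta)/(\kappa\nu\delta^\beta)\big)$.
\end{claim}
\begin{proof}
The pieces counted by $U(\delta,\nu)$ have weighted length $\delta U(\delta,\nu)$. By (F5), all but $O(m)$ of this length is marked and can be paired with marked length of the other family at the same node, with each partner used at most twice.

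Consider a pair of points that meet at a node $p$. The tops of their two $\delta$-pieces are ancestors of $p$, and are at most $4\delta$ apart. Let $y$ be the higher top. Call its piece \emph{older}, and the other piece \emph{younger}. By (F1), $y$ is $(\delta,21\nu)$-sparse.

If $y$ is $(\delta/M,21\kappa\nu)$-sparse, charge the pair to its point on the older piece. That piece contains a $(\delta/M)$-piece with top $y$. So these charges total $O(\delta\,U(\delta/M,21\kappa\nu))$.

Otherwise $n(y,\rho_y)>\kappa\nu\rho_y^\beta$ for some $\rho_y\in[\delta/M,\delta]$. Charge the pair to its point on the younger piece $P$, say of family $i$. By (F3), the $i$th coordinate of this point is within $2\rho_y$ of that of $y$. For fixed $P$, greedily select disjoint balls $B(y_l,\rho_l)$, in order of decreasing radius, from the balls $B(y,\rho_y)$ that arise. Every charged point then has its $i$th coordinate within $4\rho_l$ of some $y_l$. The ancestors of $y_l$ in its ball are ports by (F1), and they are counted in $c(P)$. By (F4), the charged points of $P$ have length at most
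\[
16\sum_l\rho_l\le16\,\delta^{1-\beta}\sum_l\rho_l^\beta\le16\,\delta^{1-\beta}c(P)/(\kappa\nu).
\]
Sum over $P$ and divide by $\delta$.
\end{proof}

\begin{claim}\label{cl:two}
For $A\delta\le R\le1$, \ $N(R/A)\le\frac CA N(R)+CA\nu R^\beta\big(U(R,21^3\nu)+m/R\big)$.
\end{claim}
\begin{proof}
The quantity $N(R/A)$ counts pairs $(P,y)$, where $P$ is an $(R/A)$-piece and $y$ is a port within $12R/A$ of a marked point of $P$. Let $\hat P$ be the $R$-piece containing $P$. Each $\hat P$ accounts for at most $CA\nu R^\beta$ pairs.

If $y$ is not an ancestor of the top of $\hat P$, then that top is an ancestor of $y$ within distance $3R$. By (F1), $\hat P$ is then counted in $U(R,21^3\nu)$. Also, the pieces $\hat P$ that are more than half unmarked have total weight at most $2m/R$. The second term of the claim covers both of these cases.

Consider the remaining pairs, say in family $1$. By (F4), each $(\hat P,y)$ arises from $O(1)$ pieces $P$. Let $T_y$ be the set of descendants of $y$ that are within $3R$ of $y$, and within $14R/A$ of it in coordinate $2$. By (F3), all nodes of $\hat P$ lie in $T_y$. The function $F=\sum_{y\text{ a port}}\mathbf 1_{T_y}$ is at most $C\nu R^\beta$ by (F2). So by (F5) the remaining pairs have weight at most
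\[
\frac CR\int F\,d\mu_1\le\frac CR\int F\,d\mu_2+C\nu R^\beta m/R.
\]

Let $P'$ be an $R$-piece of family $2$. If $T_y$ contains a marked point of $P'$, then $y$ is comparable with the top of $P'$ and within $5R$ of it. If some such $y$ is below the top, then $P'$ is counted in $U(R,21^3\nu)$, and the integral of $F$ over $P'$ is at most $CR\cdot\nu R^\beta$. Otherwise all such $y$ are counted in $c(P')$, and by (F4) each contributes $O(R/A)$ to the integral over the marked points. Summing over $P'$ proves the claim.
\end{proof}

Choose $A$ so that the factor $C/A$ in Claim~\ref{cl:two} is at most $A^{-(1-\eta)}$. Iterate that claim, starting from $N(1)\le C\nu w$, and substitute into Claim~\ref{cl:one}. With $C_A$ depending only on $A$ and $\eta$, we obtain
\begin{equation}\label{eq:rec}
U(\delta,\nu)\le C\,U(\delta/M,21\kappa\nu)+\frac{C_A}\kappa\Big(\delta^\eta w+\sum_{\delta\le R\le1}(\delta/R)^\eta U(R,21^3\nu)\Big)+\frac{C_Am}\delta.
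\end{equation}

Let $S$ be the supremum of $U(\delta,\nu)\,\delta^{-\eta/2}\nu^{-2}$ over all $\delta$ and all $\nu\ge t$. Only $\delta\ge\nu^{-1/\beta}$ matters, since otherwise no node is sparse. For such $\delta$ we have $\delta^{-1-\eta/2}\le\nu^{1+3\eta}$, because $\eta\le1/12$. The trivial bound $U\le w/\delta$ now shows that $S$ is finite, and that the terms with $\nu\ge t^4$ are at most $w/t^3$.

For $\nu<t^4$ we have $\delta\ge t^{-5}$, so \eqref{eq:rec} applies. Since $M^{\eta/2}=\kappa^4$, it bounds each of these terms by
\[
C\kappa^{-2}S+C_A\kappa^{-1}(w/t^2+S)+C_A\,m\,t^{3\eta-1},
\]
after enlarging $C_A$. For large $M$ the terms in $S$ can be absorbed. This gives $U(1,t)\le t^2S\le w/4+C_\eta t^{1+3\eta}m$. \qed

\section{Lower Bounds: Proof of Theorem~\ref{thm:lower}}

Fix $m\ge1$, and put $r_j=8\cdot16^{m-j}$ and $N=r_0$. Divide $[0,N)^2$ into unit \emph{pixels}, and for each $j\le m$ into \emph{level-$j$ squares} of side $r_j$. Each level-$(j-1)$ square has $16\times16$ children. The child in the ninth row and ninth column is a \emph{level-$j$ core}.

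The graph $G_m$ consists of a copy of the pixel grid for each $\sigma\in\{0,1\}^m$, glued as follows. The vertex $[x,\sigma]$ over pixel $x$ remembers the bit $\sigma_j$ only if $x$ lies in a level-$j$ core. Write $\sigma^j$ for $\sigma$ with bit $j$ flipped.

\begin{lemma}[Poincar\'e Inequality]\label{lem:poincare}
Let $f_\sigma$ be maps from the pixels to $\ell_1$ such that $f_\sigma=f_{\sigma^j}$ outside the level-$j$ cores. For uniform $\sigma$,
\[
\sum_{j=1}^m\frac1{r_j}\,\E\sum_x\|f_\sigma(x)-f_{\sigma^j}(x)\|_1\le C\sqrt m\;\E\sum_{x\sim y}\|f_\sigma(x)-f_\sigma(y)\|_1.
\]
\end{lemma}

Let us first deduce the theorem.

\paragraph{\SPD{} depth.} For $x$ in a level-$j$ core, every path from $[x,\sigma]$ to $[x,\sigma^j]$ must leave that core. So these distances average $\Omega(r_j)$ over the cores, which contain $N^2/256$ pixels. For a non-contracting embedding with expansion $D$, the left side in Lemma~\ref{lem:poincare} is $\Omega(mN^2)$, and the right side is $O(\sqrt m\,DN^2)$. Thus $D=\Omega(\sqrt m)$.

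We next bound the depth. Inductively, consider a component consisting of all vertices over a level-$(j-1)$ square with $\sigma_1,\dots,\sigma_{j-1}$ fixed. The outermost pixel rows and columns of the square may be missing. At each of the $15$ boundaries between rows of children, delete one adjacent row of pixels, on a side that is not the ninth row of children. Then do the same with columns, in all strips in parallel.

The deleted pixels lie in no core of level $j$ or more, so each row or column lifts to a single path. It is a shortest path, because projection to the grid does not increase distances. After $30$ steps the components have the same form one level down. So $G_m$ has \SPD{} depth at most $30m+8$, which proves (a).

\paragraph{Pathwidth and treewidth.} A \emph{level-$j$ interface} is a common side of two level-$j$ squares with the same parent. Each parent has $480$ of them. Place $m$ evenly spaced \emph{portals} on each interface. A portal remembers the bits of the cores that contain the parent square. Replace each edge of $G_m$ that crosses a level-$j$ interface by two edges of length $1+r_j/m$, through the nearest portal of that interface with consistent bits. Call the result $H_m$.

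Projection to the plane still does not increase distances, so the left side in Lemma~\ref{lem:poincare} remains $\Omega(mN^2)$. At most $2N^2/r_j$ grid edges cross level-$j$ interfaces. So for each $\sigma$ the distances in $H_m$ between adjacent pixels sum to at most
\[
2N^2+\sum_{j=1}^m\frac{2N^2}{r_j}\cdot\frac{2r_j}{m}+\sum_{j=1}^m\frac{4N^2}{r_j}=O(N^2).
\]
Hence $H_m$ also requires distortion $\Omega(\sqrt m)$.

The squares, each taken with the bits of the cores containing it, form a tree of depth $m$. For each leaf, make a bag of its $64$ pixels and the portals between the children of each of its ancestors. In depth-first order these bags form a path decomposition of width $O(m^2)$. This proves (b).

Alternatively, give each node of the tree the portals between its children, and the portals on the at most four interfaces that contain its sides. Give each leaf its pixels as well. This is a tree decomposition of width $O(m)$, which proves (c).

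\subsection{The Poincar\'e Inequality: Proof of Lemma~\ref{lem:poincare}}

By taking level sets of coordinates, we may assume that the $f_\sigma$ are $\{0,1\}$-valued. Regard them as functions on the square, constant on each pixel. The perimeter $\Per(f)=\int(|\partial_1f|+|\partial_2f|)$, taken inside the square, is the number of cut grid edges. Define
\[
\ex_f(z,w)=|f(z+w)-f(z)|+|f(z)-f(z-w)|-|f(z+w)-f(z-w)|\ge0.
\]
Let $\Omega=\{w:1\le\|w\|_\infty\le6\}$. We first treat one parent square, scaled so that its core is $O=[-\frac12,\frac12]^2$. The parent then contains $[-7,7]^2$.

\begin{claim}\label{cl:square}
Suppose that $f=f'$ outside $O$, and let $T=\{f\ne f'\}$. Let $P$ be the perimeter of $f$ in the parent, and let $E=\int_O\int_\Omega(\ex_f+\ex_{f'})\,dw\,dz$. Then $|T|\le C(sP+E/s)$ for all $s\in(0,1]$.
\end{claim}
\begin{proof}
Let $e(z)=|\{w\in\Omega:f(z+w)=f(z-w)\}|$. For $z\in T$ and such a $w$, the points $z\pm w$ are outside $O$, so one of $\ex_f,\ex_{f'}$ equals $2$. Thus $\int_Te\le E$.

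If $P$ is below a small constant, then $f$ is constant off a set of area $O(P)$. So $e\ge1$ on $O$, and $|T|\le E$. Assume then that $P\ge c$ and $|T|>0$. Put $u=2E/|T|$ and $Z=\{z\in T:e(z)\le u\}$, so that $|Z|\ge|T|/2$. Let $\ell=c'/P\le1/2$, for a small constant $c'$.

By averaging, some horizontal segment of length at most $\ell$ meets $Z$ in length at least $|T|\ell/4$. It contains points $z,z'\in Z$ with $z'-z=(h/2,0)$ and $|T|\ell/4\le h\le2\ell$. Reflection in $z$ followed by reflection in $z'$ is translation by $(h,0)$. For $2\le\|p\|_\infty\le5$, both reflections use vectors in $\Omega$, and each flips $f$ outside a set of area $u$. Hence
\[
\int_{2\le\|p\|_\infty\le5}|f(p+(h,0))-f(p)|\,dp\le2u.
\]

Consider the strip $S=[-5,5]\times[2,5]$, and let $\bar f(p)=\frac1h\int_0^hf(p+(y,0))\,dy$. Then $\int_S|f-\bar f|\le hP$ and $\int_S|\partial_1\bar f|\le2u/h$. So in $L_1(S)$ the function $f$ is within
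\[
C(hP+u/h)\le C\big(c'+uP/(c'|T|)\big)=:\Theta
\]
of a function of the second coordinate alone. Similarly, on $S'=[-5,-2]\times[-5,5]$ it is within $\Theta$ of a function of the first coordinate alone. The two strips overlap in a square, so $f$ is within $O(\Theta)$ of a constant on $S\cup S'$.

On the other hand, reflection in a point of $Z$ maps $[3,4]^2\subset S$ into $S'$, and flips $f$ outside area $u$. Therefore $1-u\le C\Theta$. For small $c'$, either $u\ge1/4$ or $uP/|T|\ge c$. The first case gives $|T|\le8E$. The second gives $|T|\le C\sqrt{EP}\le C(sP+E/s)$.
\end{proof}

Return to the pixel scale, and let $V(w)=\int|f(z+w)-f(z)|\,dz$. Each integral is over those $z$ for which all the points involved lie in $[0,N)^2$. We have $V(w)\le\|w\|_\infty\Per(f)$ and $\int\ex_f(z,w)\,dz\le2V(w)-V(2w)$. Telescoping over powers of two gives
\[
\sum_{j=1}^m\frac1{r_j}\int\ex_f(z,r_jw)\,dz\le2V(w)\le12\Per(f)\qquad(w\in\Omega).
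\]
Apply Claim~\ref{cl:square} to $f_\sigma$ and $f_{\sigma^j}$ in every level-$(j-1)$ square. Rescale, sum over squares and levels, and average over $\sigma$. The left side of Lemma~\ref{lem:poincare} is then at most $C(sm+1/s)\,\E\Per(f_\sigma)$. Take $s=1/\sqrt m$. \qed

\section{Conclusions}

The optimal $\ell_1$ distortion is $\Theta(\sqrt k)$ for \SPD{} depth $k$, and $k^{1/4+o(1)}$ for pathwidth $k$. The two families therefore have different exponents at $p=1$, although they have the same exponent for every $p>1$.

Several questions remain. We have not removed the factor $k^{o(1)}$ from Theorem~\ref{thm:upper}. Our embedding uses the minimax theorem, and we make no claim about its running time. Finally, we prove no upper bound for treewidth. Is the distortion for treewidth $k$ polynomial in $k$, and is the exponent $1/2$ of Theorem~\ref{thm:lower}(c) the right one?

\end{document}
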